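\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\M}{\mathbf M}
\newcommand{\Ha}{\mathbb H^2}
\newcommand{\Ho}{\mathbb H^3}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\Su}{\mathcal S}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\II}{\mathcal I}
\newcommand{\ff}{\mathfrak f}
\newcommand{\pk}{\mathsf p}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Marked area spectrum rigidity]{Marked area spectrum rigidity in closed hyperbolic three manifolds}
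\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The marked area spectrum of a metric on a closed hyperbolic 3-manifold $\M$ records the least area in each homotopy class of quasifuchsian surfaces. We prove that if $\M$ is arithmetic and contains a totally geodesic surface, then every negatively curved metric with the spectrum of the hyperbolic metric is hyperbolic. For arbitrary $\M$ we prove the same for metrics whose least area surfaces are uniformly stable, and in particular for all metrics $C^2$-close to the hyperbolic one. No inequality between the curvatures of the two metrics is assumed, and only nearly geodesic surfaces are used.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\M=\Gamma\backslash\Ho$ is a closed oriented hyperbolic 3-manifold with hyperbolic metric $g_0$, and $g$ is a smooth metric of negative sectional curvature on $\M$.

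\begin{definition}
For $0<\epsilon\le1$, let $\Su_\epsilon$ be the set of quasifuchsian subgroups $\Pi<\Gamma$ which are closed orientable surface groups and whose limit set is a $(1+\epsilon)$-quasicircle. Let $\Area_g(\Pi)$ be the least $g$-area of a surface in the homotopy class given by $\Pi$. The function $\Area_g$ is the marked area spectrum of $g$.
\end{definition}

\begin{definition}
The metric $g$ is uniformly stable if there are $\epsilon,\kappa>0$ such that the Jacobi operator of every least area surface representing a group in $\Su_\epsilon$ has first eigenvalue at least $\kappa$.
\end{definition}

\subsection{The motivation}
Kahn, Markovi\'c and Smilga \cite{KMS}, following Calegari--Marques--Neves \cite{CMN} and Labourie \cite{La}, treat the nearly geodesic surfaces in $\M$ as analogues of closed geodesics, with area in the role of length. They study how these surfaces distribute when ordered by area, in analogy with the theorem of Bowen and Margulis. The other basic question about closed geodesics is whether their lengths determine the metric \cite{BK}. They do when one of the two metrics is hyperbolic \cite{BCG,Ha}, and when the two metrics are close \cite{GL}. We address this question for areas.

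Rigidity of the hyperbolic area spectrum is known among metrics of sectional curvature at most $-1$ \cite{CMN}, and among metrics of scalar curvature at least $-6$ \cite{LN}. There are parallel results for $k$-surfaces \cite{ALS1,ALS2}, and related inequalities in \cite{MN}; see \cite{ALLS} for a recent discussion. In these rigidity theorems the curvature bound makes $g_0$ extremal, and the proof uses only the asymptotic ratio of area to genus. Without such a bound this ratio cannot suffice, since it can be adjusted by scaling. As far as we know, even local rigidity at $g_0$ has been open.

\subsection{The main results}

\begin{theorem}\label{thm-arith}
Suppose $\M$ is arithmetic and contains a closed totally geodesic surface. Let $g$ be any negatively curved metric on $\M$. If $\Area_g=\Area_{g_0}$ on $\Su_\epsilon$ for some $\epsilon>0$, then $g$ is isometric to $g_0$ by a diffeomorphism homotopic to the identity.
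\end{theorem}

\begin{theorem}\label{thm-stable}
The same conclusion holds for every closed hyperbolic 3-manifold $\M$ if $g$ is uniformly stable.
\end{theorem}

\begin{corollary}\label{cor-local}
For every $\M$, the metric $g_0$ has a $C^2$-neighbourhood in which it is determined, up to isometry, by its marked area spectrum.
\end{corollary}

We expect the following, but do not prove it. The extra hypotheses of the two theorems enter only in Section \ref{subsec-proof}.

\begin{conjecture}
Theorem \ref{thm-arith} holds for every closed hyperbolic 3-manifold.
\end{conjecture}

\subsection{Outline of the proof}
On a manifold with boundary, the second variation of area gives the Dirichlet-to-Neumann map of the Jacobi operator, and one can appeal to the two dimensional Calder\'on problem. This idea is due to \cite{ABN,BCFK}; see \cite{CLT,ALLS} for later work on that problem. A closed least area surface has no boundary to move. We find a substitute at infinity, in three steps.

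First we cut a closed surface along a curve, chain together $n$ copies, and close up the chain with a fixed, slightly bent piece. (Bending along a common cuff comes from \cite{KM2}.) The least area of this \emph{necklace} is a linear function of $n$ minus a small term, whose exponential rate of decay is that of Jacobi fields along the chain. By varying the surface among its finite covers we recover the Na\"im kernel of the Jacobi operator. This kernel plays the role of the Dirichlet-to-Neumann map at infinity.

Next we show that an operator on the disc with the Na\"im kernel of $\Delta+2$ is conformally equivalent to $\Delta+2$. The unknown potential has no limit at infinity, so the known uniqueness theorems do not apply. We attach to each solution a quadratic differential which obeys the argument principle. Each point then defines a functional on the disc algebra which does not vanish on invertible elements, and a theorem of Gleason--Kahane--\.Zelazko type shows that it is evaluation at a point. Degree arguments in the Calder\'on problem go back to Astala and P\"aiv\"arinta \cite{AP}.

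At this stage every hyperbolic plane has a $g$-minimal companion with the same Jacobi operator. Using Ratner's theorem we show that, when the plane moves, its companion moves with a constant multiple of the same normal velocity. This controls the volume and the entropy of $g$, and the theorem of Besson--Courtois--Gallot finishes the proof.

\subsection{How to read this paper}
Section \ref{sec-prelim} collects background. In Section \ref{sec-main} we state one lemma for each of the three steps and deduce the theorems. The lemmas are proved in Sections \ref{sec-neck}--\ref{sec-naim}, Section \ref{sec-cald}, and Sections \ref{sec-move}--\ref{sec-end}. These three parts are independent of each other.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and conventions}
The Laplacian $\Delta$ is non-negative. The Jacobi operator of a minimal surface with unit normal $\nu$ is $L=\Delta+V$, where $V=-|\mathrm{II}|^2-\mathrm{Ric}(\nu,\nu)$. When we change the metric of the surface conformally, we multiply $L$ by the conformal factor. This affects neither its solutions nor its Green function. Planes and quasicircles are cooriented, so each has an upper side. The Poisson kernel of the unit disc $\DD$ is $\pk(z,\xi)=(1-|z|^2)/|z-\xi|^2$. We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants.

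\subsection{Minimizing planes}
Each $\Pi\in\Su_1$ is represented by an immersed least area surface \cite{SY}. By Freedman--Hass--Scott \cite{FHS}, its lift to $\Pi\backslash\Ho$ is embedded, any two such lifts are equal or disjoint, and its finite covers have least area. We call the $\Pi$-invariant lift to $\Ho$ a \emph{minimizing plane}.

\begin{proposition}\label{prop-qi}
There is $C=C(g)$ such that the uniformizing map $f\colon\Ha\to D$ of any minimizing plane satisfies $C^{-1}\le|df|\le C$ and is a $C$-quasi-isometric embedding in $\Ho$. A sequence of minimizing planes meeting a fixed compact set subconverges, smoothly and with multiplicity one, to a properly embedded minimal plane with the same bounds.
\end{proposition}

\begin{proof}
Let $-k^2<0$ be an upper bound for the curvature of $g$. Stability bounds $|\mathrm{II}|$ \cite{RST}, so the curvature of $D$ is pinched between two negative constants. The Ahlfors--Schwarz lemma gives the bounds on $|df|$.

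Let $h$ be the boundary homeomorphism from $S^1$ to the limit set $\Lambda$. Let $B$ be a hyperbolic half-space, and $\rho$ the $g$-distance to its $g$-convex hull. This hull lies within bounded distance of $B$ \cite{Bo}. Where $\rho\ge1$, the trace of $\nabla^2\rho$ on any 2-plane is at least $s=k\tanh k$. So $\min(1,e^{s(1-\rho)})$ is superharmonic on $D$, and it bounds the harmonic measure of the set which $h$ maps into the open disc at infinity of $B$. Hence an arc of harmonic measure $1/4$ at $x$ has an image of definite visual diameter at $f(x)$. Since $\Lambda$ has bounded turning, four points which are equally spaced as seen from $x$ have uniformly separated images as seen from $f(x)$. Thus $h$ is uniformly quasisymmetric, and $f$ is within bounded distance of its quasi-isometric extension.

Elliptic estimates now give smooth subsequential limits $f$. A limit of embeddings can only have tangential self-intersections. By the maximum principle and unique continuation, one of these would give a non-trivial isometry $\sigma$ of $\Ha$ with $f\circ\sigma=f$. This is impossible, because $f$ is injective at infinity.
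\end{proof}

The minimizing planes of $\Pi$ form a compact ordered set, so there is a highest one $D_\Pi$. If $\Pi'$ is normal of finite index in $\Pi$, then $D_{\Pi'}$ is $\Pi$-invariant and hence equals $D_\Pi$. So $D_\Pi$ is unchanged on passing to any finite index subgroup.

\begin{proposition}\label{prop-order}
Let $D,D'$ be minimizing planes of $\Pi,\Pi'$, with limit sets $\Lambda\ne\Lambda'$. If the upper disc of $\Lambda'$ is contained in that of $\Lambda$, then $D'$ lies strictly above $D$.
\end{proposition}

\begin{proof}
Let $H=\Pi\cap\Pi'$. The part of $D'$ below $D$ is within bounded distance of both planes, so it is compact modulo $H$. By Scott's theorem \cite{Sc}, compact subsurfaces of $H\backslash D$ and $H\backslash D'$ embed in finite covers of the closed surfaces. So both surfaces minimize area under compactly supported homotopies. Now $H\backslash\Ho\cong(H\backslash D)\times\R$. If the part below were non-empty, an innermost piece would cut off a compact product region between the two surfaces. This is excluded by exchanging the two sides and rounding the corner \cite[\S4]{FHS}. The maximum principle makes the inequality strict.
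\end{proof}

\subsection{The Martin and Na\"im kernels}
Let $L=\Delta+V$ on $\Ha$, with $V$ bounded and $L\ge\kappa>0$, and let $G$ be its Green function. Ancona \cite{An} proved the following, with constants depending only on $\kappa$ and $\sup|V|$.
\begin{itemize}
\item[(G1)] If $y$ is within bounded distance of the segment $[x,z]$, and the three points are at distance at least $1$ from each other, then $G(x,z)\asymp G(x,y)G(y,z)$.
\item[(G2)] If $x,x'$ and $z,z'$ lie in two half-planes at distance $T\ge1$, then $G(x,z)G(x',z')=(1+O(e^{-\delta T}))\,G(x,z')G(x',z)$, for some $\delta>0$.
\end{itemize}
So the Martin and Na\"im kernels
$$
K(x,\xi)=\lim_{y\to\xi}\frac{G(x,y)}{G(o,y)},\qquad
\Theta(\xi,\eta)=\lim_{y\to\xi,\,z\to\eta}\frac{G(y,z)}{G(o,y)G(o,z)}
$$
exist and are continuous. We allow ourselves to \emph{renormalize} them, multiplying $K$ by $\varphi(\xi)$ and $\Theta$ by $\varphi(\xi)\varphi(\eta)$, where $\varphi>0$ is continuous. For $\Delta+2$ on $\DD$ we have $K=\pk^2$.

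If $\xi,\eta,\zeta$ are uniformly separated as seen from $x$, then (G1) gives
\begin{equation}\label{eq-K1}
K(x,\xi)^2\asymp\Theta(\xi,\eta)\,\Theta(\xi,\zeta)/\Theta(\eta,\zeta).
\end{equation}
If $\xi,\xi'$ are at small visual distance $r$ as seen from $x$, and $\eta$ is opposite to $\xi$, then (G2) gives
\begin{equation}\label{eq-K2}
K(x,\xi)/K(x,\xi')=(1+O(r^\delta))\,\Theta(\eta,\xi)/\Theta(\eta,\xi').
\end{equation}

\subsection{Good surfaces}
For small $\eta$, a group in $\Su_\eta$ has a unique $g_0$-minimizing plane, whose principal curvatures are $O(\eta)$ \cite{Se}. Let $a$ be a closed hyperbolic geodesic of complex length $\ell+i\vartheta$, with $|\vartheta|<\pi$. A unit normal field along $a$ is \emph{slow} if it turns at the constant rate $|\vartheta|/\ell$ relative to parallel transport. The slow fields form a circle.

We say that $\Pi\in\Su_\eta$ is \emph{$\eta$-aligned} with $(a,v)$ if it contains $a$ and, all along the axis, the plane spanned by $\dot a$ and $v$ is within $\eta$ of the tangent planes of the $g_0$-minimizing plane. We call $a$ \emph{$\eta$-good} if for every slow $v$ some $\Pi\in\Su_\eta$ is $\eta$-aligned with $(a,v)$. These groups $\Pi$ are then also called $\eta$-good.

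\begin{theorem}[Kahn--Markovi\'c]\label{thm-km}
Given $\eta>0$, every sufficiently long closed geodesic with sufficiently small $|\vartheta|$ is $\eta$-good.
\end{theorem}

This is what the construction of \cite{KM1} provides. The feet of good pants equidistribute around every good curve, and all these pants are assembled into closed surfaces. The local-to-global theorem (see also the appendix of \cite{KW}) controls the tangent planes along the cuffs.

In particular, a closed orientable totally geodesic surface is $\eta$-good for every $\eta$. By mixing of the frame flow, long closed geodesics with small $\vartheta$ pass close to every frame. So every plane in $\Ho$ is a limit of $g_0$-minimizing planes of $\eta_n$-good groups with $\eta_n\to0$.

\section{The main lemmas and the proofs of the theorems}\label{sec-main}

\subsection{Areas determine the Na\"im kernel}

\begin{lemma}\label{lemma-A}
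For every $\epsilon>0$ there is $\eta>0$ with the following property. Suppose $\Area_g=\Area_{g_0}$ on $\Su_\epsilon$. Let $\Pi$ be $\eta$-good, and let $D$ and $D^0$ be its highest minimizing planes for $g$ and $g_0$. Then $\Pi\backslash D$ is strictly stable, and after renormalizing, the Jacobi operators of $D$ and $D^0$ have the same Na\"im kernel on the limit set of $\Pi$.
\end{lemma}

\subsection{A Calder\'on problem at infinity}

\begin{definition}\label{def-model}
A model consists of a copy $X$ of the hyperbolic plane, an operator $L=\Delta+V$ on $X$ with $V$ and all its derivatives bounded, a Lipschitz quasi-isometry $\psi\colon X\to\DD$, and a positive continuous function $K$ on $X\times S^1$, such that $LK(\cdot,\xi)=0$ and
$$
K(x,\xi)=R(x,\xi)\,\pk(\psi(x),\xi)^2.
$$
Here $\log R(x,\cdot)$ must be bounded in $C^\delta$, for some $\delta>0$, with respect to the visual metric at $\psi(x)$ and uniformly in $x$.
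\end{definition}

\begin{lemma}\label{lemma-B}
In every model $V\equiv2$, and $\psi$ is within bounded distance of an isometry $\phi\colon X\to\DD$.
\end{lemma}

\subsection{Standard planes}

\begin{definition}
A standard plane over a hyperbolic plane $P\subset\Ho$ is a conformal minimal embedding $F\colon P\to(\Ho,g)$ such that $F$ is within bounded distance of the inclusion, $F(P)$ is a limit of minimizing planes, and the Jacobi operator pulls back to $\Delta+2$ on $P$.
\end{definition}

By Proposition \ref{prop-qi}, $F$ is a uniform quasi-isometry with the same boundary values as the inclusion. So $d(F(x),x)\le C(g)$, and standard planes meeting a given compact set form a compact family. Write $P<P'$ if the closed upper disc of $P'$ lies in the open upper disc of $P$. In that case, by Proposition \ref{prop-order} and the maximum principle, each standard plane over $P'$ lies strictly above each standard plane over $P$.

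\begin{lemma}\label{lemma-C}
If there is a standard plane over every $P$, then $g$ has constant curvature.
\end{lemma}

\subsection{Proofs of Theorems \ref{thm-arith} and \ref{thm-stable}}\label{subsec-proof}
Let $\Pi,D,D^0$ be as in Lemma \ref{lemma-A}, with Martin kernels $K,K^0$ normalized so that the Na\"im kernels agree. Let $\psi\colon D\to D^0$ be the hyperbolic nearest point projection, which is a uniform quasi-isometry. By \eqref{eq-K1} and \eqref{eq-K2},
\begin{equation}\label{eq-R}
K(x,\xi)=R(x,\xi)\,K^0(\psi(x),\xi),
\end{equation}
where $\log R(x,\cdot)$ is bounded in $C^\delta$ for the visual metric at $\psi(x)$. The bound and $\delta$ depend only on $g$ and on a positive lower bound for the first eigenvalue of $\Pi\backslash D$.

In Theorem \ref{thm-arith}, take $\Pi$ Fuchsian. Then $D^0$ is a hyperbolic plane $P$, we have $K^0=\pk^2$, and \eqref{eq-R} defines a model. By Lemma \ref{lemma-B}, $\phi^{-1}$ is a standard plane over $P$. The commensurator of $\Gamma$ is dense in $\mathrm{PSL}(2,\C)$, so these $P$ are dense among all planes. By compactness there is a standard plane over every plane.

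In Theorem \ref{thm-stable}, take any $P$ and $\eta_n$-good groups $\Pi_n$ with $D_n^0\to P$ and $\eta_n\to0$. The Jacobi operators of $D^0_n$ converge to $\Delta+2$ and are uniformly positive. So their Green functions converge, and by (G2) so do their Martin kernels, normalized at a base point. The bounds in \eqref{eq-R} are uniform because $g$ is uniformly stable. A subsequential limit is therefore a model, and Lemma \ref{lemma-B} gives a standard plane over $P$.

In both cases $g$ has constant curvature by Lemma \ref{lemma-C}. By Mostow rigidity, it is isometric to $c^2g_0$ by a map homotopic to the identity. Comparing areas gives $c=1$. \qed

\subsection{Proof of Corollary \ref{cor-local}}
Let $g_n\to g_0$ in $C^2$, and let $D_n$ be a $g_n$-minimizing plane of a group in $\Su_{1/n}$, with any base point. The constant in Proposition \ref{prop-qi} is uniform in $n$, since the estimate of \cite{RST} uses only a bound on sectional curvature. After translating by $\Gamma$, a subsequence converges in $C^2$ to a minimal plane in $\Ho$ with round boundary, which is totally geodesic. So the potential $V$ at the base point tends to $2$. Hence every metric $C^2$-close to $g_0$ is uniformly stable. \qed

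\section{The areas of necklaces}\label{sec-neck}

In this section $g$ is any negatively curved metric, possibly $g_0$.

\subsection{The construction}
Given $\epsilon$, choose a small angle $\theta$, then $\eta$ much smaller than $\theta$, and a large width $w_0$. Let $\Pi$ be $\eta$-good and aligned with $(a,v)$. Denote its surface by $\Sigma$ and its limit set by $\Lambda$. Measure angles about $a$ from $v$, with the upper side at angles in $(0,\pi)$.

Take closed surfaces $\Sigma_\pm$ aligned with the slow fields at angles $\pm\theta$. After passing to finite covers \cite{Sc}, $a$ is a simple non-separating curve in each, with a collar of width $w_0$. Cut both along $a$, and glue the side of $\Sigma_-$ at angle $-\theta$ to the side of $\Sigma_+$ at angle $\pi+\theta$. The result is a surface $A$ with two boundary curves, which leaves $a$ at angles $\pi-\theta$ and $\theta$.

A finite cover $\Sigma'\to\Sigma$, with group $\Pi'$, is \emph{admissible} if $a$ has a given lift $c$ of degree one which is simple, non-separating, and has a collar of width $w_0$. Intersection with $c$ defines $\iota\colon\Pi'\to\Z$, and an infinite cyclic cover with deck generator $\tau$. Let $c_k=\tau^kc_0$ be the lifts of $c$, and $Y_{p,q}$ the subsurface between $c_p$ and $c_q$. We call the $Y_{k,k+1}$ \emph{cells}. The \emph{necklace} $Y_{p,q}\cup A$ is obtained by gluing angle $0$ to angle $\pi-\theta$, and angle $\pi$ to angle $\theta$. Denote its group by $\Pi_{p,q}$.

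The pieces of a necklace can be immersed with principal curvatures $O(\eta)$ and boundary on $a$. They meet along creases of angle $O(\theta)$, which are far apart. Smoothing the creases gives principal curvatures $O(\theta)$, so $\Pi_{p,q}\in\Su_\epsilon$ by \cite{Ep}.

Each lift $\wt Y$ of $Y_{p,q}$ to the universal cover of $\Sigma$ determines a conjugate of $\Pi_{p,q}$. Its limit set $\Lambda_{\wt Y}$ is obtained from $\Lambda$ by replacing the arc behind each boundary line of $\wt Y$ by a new arc. Seen from that line, the new arc is raised by an angle $\theta+O(\eta+e^{-w_0})$. So it lies in the upper disc of $\Lambda$, within bounded Poincar\'e distance of the geodesic with the same endpoints. Hence there is an integer $m$ such that the upper disc of $\Lambda_{\wt Y}$ is contained in that of $\Lambda_{\wt Y'}$ whenever $\wt Y'\supset\wt Y$ is a lift of $Y_{p',q'}$ with $p'\le p-m$ and $q'\ge q+m$. Let $D_{\wt Y}$ be the highest minimizing plane of the necklace, and $D=D_\Pi$. By Proposition \ref{prop-order},
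\begin{equation}\label{eq-mono}
D<D_{\wt Y'}<D_{\wt Y}.
\end{equation}

Set $S'=\Pi'\backslash D$, let $\wh S$ be its infinite cyclic cover, and regard the $Y_{p,q}$ as subsurfaces of $\wh S$ with geodesic boundary.

\begin{proposition}\label{prop-graph}
For every $\delta>0$ there is $J$ such that the least area surface of $\Pi_{p,q}$ contains, as a subsurface, the normal graph over $Y_{p+J,q-J}$ of a positive function $u_{p,q}$ of $C^3$ norm at most $\delta$.
\end{proposition}

\begin{proof}
By \eqref{eq-mono} and Proposition \ref{prop-qi}, the planes $D_{\wt Y}$ converge smoothly, as $\wt Y$ exhausts the universal cover, to a plane $D_\infty\ge D$. The construction is equivariant, so $D_\infty$ is $\Pi'$-invariant. This gives small graphs over the corresponding parts of $D_\infty$. Such a graph embeds in the closed surface when $J$ is large, because its translates by elements not preserving $\wt Y$ lie beyond the boundary lines of $\wt Y$.

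It remains to see that $D_\infty=D$. We have
$$
(n-2J)(1-C\delta)\Area(\Pi'\backslash D_\infty)\le\Area_g(\Pi_{0,n})\le n\Area(S')+C,
$$
where the upper bound comes from closing up $Y_{0,n}\subset\wh S$ with a fixed map of $A$. So $D_\infty$ is a minimizing plane of $\Pi'$. Since $D$ is the highest one, $D_\infty=D$.
\end{proof}

\subsection{The decay rate}
Let $\lambda(t)$ be the principal eigenvalue of the Jacobi operator $L$ of $\wh S$ on functions with $u\circ\tau=e^tu$. The function $\lambda$ is even, strictly concave and tends to $-\infty$ (see \cite{LP}), and $\lambda(0)\ge0$ by stability. So there is a unique $\mu\ge0$ with $\lambda(\pm\mu)=0$. A positive solution of $Lu=0$ with $u\circ\tau=e^tu$ exists exactly when $t=\pm\mu$. Set
$$
\EE(n)=\Area_g(\Pi_{0,n})-n\Area_g(\Pi').
$$

\begin{proposition}\label{prop-rate}
The sequence $\EE(n)$ has a finite limit $\EE(\infty)$, and
$$
\lim_{n\to\infty}\frac1n\log\big(\EE(\infty)-\EE(n)\big)=-\mu.
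$$
\end{proposition}

The area density of the graph of $u$ is $1+\frac12(|\nabla u|^2+Vu^2)$ plus terms of higher order. The difference of two small minimal graphs solves a linear equation whose coefficients are close to those of $L$. We need the following estimate for rounding a crease.

\begin{claim}\label{claim-round}
Let $B=Y_{k,k+l}$ with $l$ fixed. Let $v,v'$ be minimal graphs over $B$ of sufficiently small $C^3$ norm. Suppose $v-v'\ge s$ at one point and $v-v'\le-s$ at another, both outside the first and last cells of $B$. Then a deformation supported in $B$ lowers the area of the graph of $\max(v,v')$ by at least $s^2/C$.
\end{claim}

\begin{proof}
Put $h=v-v'$. Let $\BB$ be the symmetric form obtained by averaging the second derivative of area over the segment from $v'$ to $v$. Since $L\ge0$ on $\wh S$, the form $\BB$ is coercive on $H^1_0(B)$. We have $\BB(h,\cdot)=0$, and the first variation of area at $\max(v,v')=v'+h^+$ is $\BB(h^+,\cdot)$.

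Let $z$ solve $\BB(z,\cdot)=0$ with boundary values $h^+$. Then $z$ and $z-h$ are non-negative solutions, and each is at least $s$ at one of the two points. By Harnack's inequality, $z-h^+=\min(z,z-h)\ge s/C$ on the support of a fixed bump function $\zeta\ge0$. Let $\chi\in H^1_0(B)$ solve $\BB(\chi,\varphi)=\int\zeta\varphi$ for all $\varphi\in H^1_0(B)$. Then $\chi$ is bounded in $C^1$, and
$$
\BB(h^+,\chi)=\BB(h^+-z,\chi)\le-s/C.
$$
Adding a small multiple of $s\chi$ proves the claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop-rate}}
\emph{The upper bound.} Cut off $u_{0,n}$ near both ends and close up its graph. This gives a competitor for a cyclic cover of $S'$, so $\EE(n)$ is bounded below. Now cut off $u_{0,n}$ in the middle instead, and insert $N-n$ cells of $\wh S$. This gives
\begin{equation}\label{eq-insert}
\EE(N)\le\EE(n)+C\|u_{0,n}\|^2\qquad(N\ge n),
\end{equation}
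where the $C^1$ norm is taken over a bounded number of middle cells. That norm tends to zero, so $\EE(n)$ converges.

Let $0<t<\mu$. The positive eigenfunctions with multipliers $e^{\pm t}$ are strict supersolutions of $L$. For $J$ large they are also strict supersolutions of the linear equation satisfied by $u_{0,n}$. By the maximum principle, $u_{0,n}\le C(e^{-tk}+e^{-t(n-k)})$ on the $k$th cell. So \eqref{eq-insert} gives $\EE(\infty)-\EE(n)\le Ce^{-tn}$. When $\mu=0$ the upper bound is trivial.

\emph{The lower bound.} Fix $J$ large. Choose $N_j\to\infty$ so that $u_{0,N_j}\to u^-$ on $Y_{J,\infty}$ and $u_{-N_j,0}\to u^+$ on $Y_{-\infty,-J}$. The function $u^-$ tends to zero at infinity. It is not identically zero, for otherwise the limit plane would equal $D$ by unique continuation, although its boundary contains raised arcs. So $u^->0$.

By \eqref{eq-mono}, $u_{-m,N_i-m}<u_{0,N_j}$ for $i$ much larger than $j$. Hence
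$$
d=u^--u^-\circ\tau^m\ge0.
$$
This function is not identically zero. It solves a linear equation whose coefficients tend to those of $L$ at infinity, so it is positive. Let $\rho$ be the lower limit of $d(\tau x)/d(x)$ as $x\to\infty$. Normalize $d$ at points realizing this lower limit, and pass to a limit using Harnack's inequality. We get a positive solution $d_\infty$ of $L$ with $d_\infty\circ\tau\ge\rho\,d_\infty$, and equality at one point. By the strong maximum principle equality holds everywhere, so $\rho\ge e^{-\mu}$. Therefore $d\ge e^{-(\mu+o(1))k}$ on the $k$th cell. The symmetric statements hold for $u^+$.

For large $n$ consider $h=u^--u^+\circ\tau^{-n}$ on $Y_{J,n-J}$. It is positive on the first $5m$ cells and negative on the last $5m$ cells. Each point is within about $n/2$ cells of one of the two ends, so
$$
h-h\circ\tau^m\ge s_n,\qquad s_n=e^{-(\mu+o(1))n/2}.
$$
Follow a $\tau^m$-orbit to the place where $h$ changes sign. We find two points, $3m$ cells apart, at which $h\ge s_n$ and $h\le-s_n$.

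Now let $N=N_j$ be much larger than $n$. On $Y_{J,n-J}$ put $v=u_{0,N}$ and $v'=u_{0,N}\circ\tau^{N-n}$. Their graphs are disjoint subsurfaces of the least area surface of $\Pi_{0,N}$. Replace them by the graphs of $\max(v,v')$ and $\min(v,v')$, which preserves total area. We have $v>v'$ at the left end and $v<v'$ at the right end. So the first graph closes up with the piece containing $A$ to represent $\Pi_{0,n}$. The second closes up with the middle piece to represent the cyclic cover of $S'$ of degree $N-n$, and that surface has area at least $(N-n)\Area(S')$. Claim \ref{claim-round} gives $\EE(N)\ge\EE(n)+s_n^2/C$. Letting $j\to\infty$ completes the proof. \qed

\section{Proof of Lemma \ref{lemma-A}}\label{sec-naim}

Take $\eta$ as in Section \ref{sec-neck}. For every admissible cover, the sequence $\EE(n)$ is the same for $g$ and $g_0$. By Proposition \ref{prop-rate}, so is $\mu$. For $g_0$ the potential is positive, so $\mu>0$. Hence $\lambda(0)>0$ for $g$ as well, and $S=\Pi\backslash D$ is strictly stable. The Green function of $S$ is then finite, so the Green function $G$ of $D$ is summable over $\Pi$-orbits. The estimates below hold for both metrics.

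\subsection{From decay rates to the Green function}
Fix $o\in D$ slightly to the left of the geodesic covering $a$, and not on any of its translates. We claim that
\begin{equation}\label{eq-sum}
e^{-\mu}\asymp\sum_{h\in\Pi',\ \iota(h)=1}G(o,ho),
\end{equation}
with constants independent of the admissible cover. The sum equals $\wh G(o,\tau o)$, where $\wh G$ is the Green function of $\wh S$. Let $u$ be the positive solution with $u\circ\tau=e^{-\mu}u$ and $u(o)=1$. The curve $c_0$ has fixed length. On it $u\asymp1$ by Harnack's inequality, and $\wh G(o,\cdot)\asymp1$ because $\wh G$ lies between the Green functions of $D$ and $S$. Both functions tend to zero at the right end. By the maximum principle they are comparable everywhere to the right of $c_0$. Evaluating at $\tau o$ proves \eqref{eq-sum}.

Let $\gamma\in\Pi$ have an axis which crosses that of $a$. For large $k$, the group $H_k=\langle a,\gamma^k\rangle$ uniformizes a one-holed torus in which $a$ has a wide collar. By \cite{Sc}, $H_k$ is the intersection of a decreasing sequence of groups of admissible covers, in which the core of this torus embeds. After inverting $\gamma$ if necessary, $\iota(\gamma^k)=1$. By summability, the sums in \eqref{eq-sum} converge to the corresponding sum over $H_k$.

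For large $k$, reduced words in $a$ and $\gamma^k$ trace uniform quasigeodesics. By (G1) and the summability of $G$ over $\langle a\rangle$, the words with $j$ letters $\gamma^{\pm k}$ contribute at most $C(C\,G(o,\gamma^ko))^j$. Since $G(o,\gamma^ko)\to0$, the sum over $H_k$ is comparable to $G(o,\gamma^ko)$, uniformly in $k$. As $\mu$ is the same for both metrics, so is
$$
l(\gamma)=-\lim_{k\to\infty}\frac1k\log G(o,\gamma^ko).
$$
This number is a conjugacy invariant. So it agrees for the two metrics on the set $\Pi^*$ of elements whose axis crosses some translate of the axis of $a$.

\subsection{Cross ratios}
We use Otal's method \cite{Ot}. Suppose $h$ tends to infinity in $\Pi$, with its axis meeting a fixed compact set. Applying (G2) to $G(o,h^{k+1}o)=G(h^{-1}o,h^ko)$ and letting $k\to\infty$ gives
$$
e^{-l(h)}=(1+o(1))\,G(o,ho)\,\Theta(h^-,h^+),
$$
where $h^\pm$ are the fixed points. Let $\alpha,\beta\in\Pi^*$ have distinct fixed points. Then $\alpha^n\beta^n\in\Pi^*$ for large $n$. Since $G(o,\alpha^n\beta^no)=G(\alpha^{-n}o,\beta^no)$, we obtain
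$$
\lim_{n\to\infty}e^{\,l(\alpha^n)+l(\beta^n)-l(\alpha^n\beta^n)}
=\frac{\Theta(\alpha^-,\beta^+)\,\Theta(\beta^-,\alpha^+)}{\Theta(\alpha^-,\alpha^+)\,\Theta(\beta^-,\beta^+)}.
$$
The axes of elements of $\Pi^*$ are dense among all geodesics. So the two Na\"im kernels have the same cross ratios. Their quotient is symmetric, and therefore has the form $\varphi(\xi)\varphi(\eta)$ with $\varphi$ positive and continuous. \qed

\section{Proof of Lemma \ref{lemma-B}}\label{sec-cald}

\subsection{Boundary data}
Fix a model. Identify the circle at infinity of $X$ with $S^1$ by $\psi$, and orient $X$ accordingly. For a real continuous function $f$ on $S^1$, set
$$
u_f(x)=\frac1{2\pi}\int_{S^1}K(x,\xi)f(\xi)\,|d\xi|.
$$
A superscript $0$ refers to the model with $X=\DD$, $V=2$, $\psi=\mathrm{id}$ and $K=\pk^2$.

If we compose $\psi$ with a M\"obius map and keep $R$, we get a model with the same constants. The functions $u_f$ do not change, provided $f$ is transformed as a vector field. So we may work in the upper half-plane, and we may \emph{recentre} at any $x$ by moving $\psi(x)$ to the base point. Recentred models with given constants form a compact family.

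Let $E$ be the three dimensional space of M\"obius vector fields. These are the trigonometric polynomials of degree at most one on $S^1$, or the quadratic polynomials on $\R$.

\begin{proposition}\label{prop-sign}
If $f\ne0$ and $u_f$ vanishes to order $k$ at some point, then $f$ changes sign at least $2k$ times.
\end{proposition}

\begin{proof}
The quotient $u_f/u_1$ satisfies the maximum principle. Since $R\asymp1$, it extends continuously to the circle with boundary values $f$. So every nodal domain reaches the circle at a point where $f$ has the same strict sign. Near the zero there are $2k$ sectors of alternating sign. Join each to such a boundary point inside its nodal domain. Two arcs from sectors of the same sign cannot meet again, since they would enclose a sector of the opposite sign. So the $2k$ arcs end at points where the signs of $f$ alternate.
\end{proof}

\subsection{The quadratic differential of a solution}
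Elements of $E$ change sign at most twice, so the map sending $e\in E$ to the 1-jet of $u_e$ at $x$ is an isomorphism. For any solution $u$ of $Lu=0$, let $\kappa_u(x)\in E$ be the element $e$ for which $u-u_e$ has zero 1-jet at $x$. In a fixed conformal coordinate $\zeta$ on $X$, put
$$
Q_u(x)=\partial_\zeta^2(u-u_e)(x),\qquad e=\kappa_u(x).
$$
By the equation, $Q_u(x)=0$ exactly when $u-u_e$ vanishes to some order $k\ge3$ at $x$. Unless $u=u_e$, this order is finite by unique continuation, and the leading term of $u-u_e$ is a harmonic polynomial. Now $Q_u$ is $\partial^2_\zeta u$ plus terms of lower order, and $Q_{u_e}=0$. So in a coordinate centred at $x$,
\begin{equation}\label{eq-index}
Q_u=b\,\zeta^{k-2}+O(|\zeta|^{k-1}),\qquad b\ne0.
\end{equation}
Thus the zeros of $Q_u$ are isolated, have positive index, and persist under perturbation. We abbreviate $\kappa_{u_f}$ and $Q_{u_f}$ to $\kappa_f$ and $Q_f$. By Proposition \ref{prop-sign}:
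\begin{itemize}
\item[($*$)] if $f\notin E$, and $f-e$ changes sign at most four times for each $e\in E$, then $Q_f$ has no zeros.
\end{itemize}

For $n\ge0$, the datum $e^{in\theta}$ gives $u^0=z^n\big(n+\frac{1+|z|^2}{1-|z|^2}\big)$. The operator $Q^0$ is $\partial_z^2-\frac{2\bar z}{1-|z|^2}\partial_z$, because this expression annihilates $u^0_e$ for $e\in E$. A direct computation gives $Q_f^0=q_f$, where
$$
q_f(z)=\sum_{n\ge2}(n^3-n)\hat f(n)z^{n-2}.
$$

\subsection{Behaviour at infinity}

\begin{proposition}\label{prop-blow}
Suppose $f_n\to f$ in $C^\infty(S^1)$ and $x_n\to\xi\in S^1$.
\begin{enumerate}
\item $\kappa_{f_n}(x_n)$ tends to the element of $E$ with the same 2-jet as $f$ at $\xi$.
\item If $q_f(\xi)\ne0$, then $Q_{f_n}(x_n)\ne0$ for large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to argue along a subsequence. Use the upper half-plane, with $\xi$ finite and $\psi(x_n)=s_n+iy_n$. Let $e_n\in E$ be the quadratic Taylor polynomial of $f_n$ at $s_n$. Recentre at $x_n$ by $t=s_n+y_n\tau$, and assume that the recentred models, with kernels $K_n$, converge. Then $u_{f_n-e_n}=y_n^2u_{h_n}$, where
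$$
h_n(\tau)=y_n^{-3}(f_n-e_n)(s_n+y_n\tau).
$$
A vector field on the circle is $O(t^2)$ at infinity. So $|h_n|\le C|\tau|^3$, and $h_n\to\alpha\tau^3$ pointwise for some $\alpha\in\R$.

The H\"older condition on $R$ gives positive solutions $k_n$ with
$$
K_n(x,\tau)=k_n(x)(1+\tau^2)^{-2}+O\big((1+|\tau|)^{-4-\delta}\big),
$$
locally uniformly in $x$. Put $m(h)=\int h(\tau)(1+\tau^2)^{-2}d\tau$. Up to a constant factor,
\begin{equation}\label{eq-split}
u_h(x)=\int h(\tau)\big[K_n(x,\tau)-k_n(x)(1+\tau^2)^{-2}\big]d\tau+m(h)k_n(x).
\end{equation}
The numbers $m(h_n)$ are bounded. Indeed, for $|\tau|\le1/y_n$ the function $h_n$ is an odd cubic plus $O(y_n\tau^4)$, and beyond that it is $O(\tau^2/y_n)$. Assume $m(h_n)\to m$. By \eqref{eq-split} and dominated convergence, $u_{h_n}$ converges to a solution $U$ on the limit model, which depends only on $(\alpha,m)$.

In particular, $\kappa_{h_n}$ is bounded at the base point. Undoing the rescaling gives $\kappa_{f_n}(x_n)=e_n+O(y_n)$, which proves (1).

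For (2), note that $(\alpha,m)\ne(0,0)$. Otherwise \eqref{eq-split} for the model with superscript $0$ would give $u^0_{h_n}\to0$, whereas $Q^0_{h_n}$ tends to a non-zero multiple of $q_f(\xi)$. Next, $U$ is not of the form $u_e$. Indeed, $U/u_1$ has boundary values $\alpha\tau^3$ at finite points. So $U=u_e$ would force $\alpha=0$ and $e=0$, and then $m=0$.

Now let
$$
h_n^*(\tau)=\frac{\alpha\tau^3+m\tau^4/(\pi n)}{1+\tau^2/n^2}.
$$
Then $|h_n^*|\le C|\tau|^3$, $h_n^*\to\alpha\tau^3$ and $m(h_n^*)\to m$. So $u_{h_n^*}\to U$ as well. For $e\in E$, the numerator of $h_n^*-e$ is a non-zero polynomial of degree at most four. By ($*$), $Q_{h_n^*}$ has no zeros. Since zeros persist under perturbation, $Q_U$ has no zeros. So $Q_{h_n}$ does not vanish at the base point for large $n$.
\end{proof}

\subsection{The map $\phi$}
Let $\mathcal O$ be the algebra of functions holomorphic near $\overline\DD$. Each $q\in\mathcal O$ equals $q_f$ for a real analytic $f$, unique modulo $E$. Write $Q[q]=Q_f$. This depends $\R$-linearly on $q$.

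\begin{proposition}\label{prop-free}
If $q$ has no zeros in $\overline\DD$, then $Q[q]$ has no zeros in $X$.
\end{proposition}

\begin{proof}
Let $q_s(z)=q(sz)$. The set of $s\in[0,1]$ for which $Q[q_s]$ has a zero is open by \eqref{eq-index}. It is closed, because by Proposition \ref{prop-blow} zeros cannot escape to infinity. It does not contain $0$, by ($*$), since a constant $q$ corresponds to a trigonometric polynomial of degree two. So it is empty.
\end{proof}

Fix $x\in X$. The $\R$-linear map $B_x\colon\C\to\C$ which sends a constant $b$ to $Q[b](x)$ is invertible. Set $\chi_x(q)=B_x^{-1}Q[q](x)$. Then $\chi_x$ fixes constants, so $Q[q-\chi_x(q)](x)=0$. By Proposition \ref{prop-free},
$$
\chi_x(q)\in q(\overline\DD).
$$
So $\chi_x$ extends continuously to the disc algebra, with the same property.

The theorem of Kowalski and S\l odkowski \cite{KS} says that a function $\chi$ on a complex Banach algebra is complex linear and multiplicative if $\chi(0)=0$ and $\chi(q)-\chi(q')$ always lies in the spectrum of $q-q'$. Therefore $\chi_x$ is evaluation at a point $\phi(x)\in\overline\DD$, that is,
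\begin{equation}\label{eq-eval}
Q_f(x)=B_x\,q_f(\phi(x)).
\end{equation}
The boundary datum of $z^n$ is $O(n^{-3})$, so $\phi(x)^n\to0$ and $\phi(x)\in\DD$. The point $\phi(x)$ is determined by the kernel of $f\mapsto Q_f(x)$, so it is compatible with recentring. By compactness of the family of models, $\phi$ is within bounded distance of $\psi$. In particular it is proper and has degree one.

The map $\phi(x)=\chi_x(z)$ is smooth. Apply \eqref{eq-index} and \eqref{eq-eval} to $q=z-\phi(x_0)$. This shows that $x_0$ is isolated in its fibre and has local degree $\pm(k-2)$, with a sign independent of $x_0$. Since the total degree is one, $\phi$ is injective and $k=3$ everywhere. Thus $\phi$ is a diffeomorphism.

\subsection{Identifying the operator}
Differentiate the definition of $\kappa_f$. At $x$, the 1-jet of the solution corresponding to $d\kappa_f(v)$ has value zero, and its differential is the Hessian of $u_f-u_{\kappa_f(x)}$ applied to $v$. So $d\kappa_f$ is an $\R$-linear function of $Q_f(x)$. As $f$ and $v$ vary, its values span the plane $E_x=\{e\in E:u_e(x)=0\}$.

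Use $z=\phi(x)$ as a coordinate. By \eqref{eq-eval}, there is a 1-form $\omega$ with values in $E\otimes\C$, independent of $f$, such that
$$
d(\kappa_f-\kappa^0_f)=\operatorname{Re}(q_f\,\omega).
$$
The right side is closed for $q_f=1,i,z,iz$. So $d\omega=0$ and $dz\wedge\omega=0$, which means that $\omega$ is holomorphic. Hence $\kappa_f-\kappa_f^0$ is harmonic. It tends to zero at the circle by Proposition \ref{prop-blow}(1), so it vanishes.

It follows that $E_x=E^0_{\phi(x)}$. So there is a smooth function $r>0$ with $u_e=r\cdot(u^0_e\circ\phi)$ for $e\in E$. Taking $e=\kappa_f(x)$ at each point gives $u_f=r\cdot(u_f^0\circ\phi)$ for all analytic $f$.

The 2-jets of the $u^0_f$ at a point fill the kernel of $\Delta+2$ on 2-jets. So the operator $v\mapsto L(r\cdot(v\circ\phi))$ is a function times $\Delta+2$. Comparing second order terms shows that $\phi$ is conformal, and hence an isometry. The first order terms show that $r$ is constant, and the remaining terms give $V=2$. \qed

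\section{Moving a standard plane}\label{sec-move}

From now on we assume that there is a standard plane over every hyperbolic plane. The goal of this section is the following.

\begin{proposition}\label{prop-speed}
The standard plane $F_P$ over $P$ is unique, and $F_P(P)$ depends on $P$ in a $C^1$ way. There is $c>0$ such that, for any motion of $P$, the normal velocity of $F_P(P)$ at $F_P(x)$ is $c$ times the normal velocity of $P$ at $x$.
\end{proposition}

\subsection{The gap between two planes}
Let $F,F'$ be standard planes over $P<P'$. Let $w(x)\in(0,\infty]$ be the time at which the upward normal geodesic from $F(x)$ first meets $F'(P')$. The two planes are disjoint. By compactness and the maximum principle, where $w$ is small the upper plane is a normal graph over a large ball. There, Harnack's inequality and elliptic estimates give
$$
|\nabla w|\le Cw,\qquad|(\Delta+2)w|\le Cw^2.
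$$
For a large constant $N$, put $\beta(s)=s-Ns^2$ when $s\le1/2N$, and $\beta(s)=1/4N$ otherwise. Define the \emph{gap} $W(F,F')=\beta(w)$. The identity
$$
(\Delta+2)\beta(w)=\beta'(w)(\Delta+2)w-\beta''(w)|\nabla w|^2+2(\beta(w)-w\beta'(w))
$$
shows that on all of $P$,
\begin{equation}\label{eq-gap}
(\Delta+2)W\asymp W^2,\qquad|\nabla W|\le CW.
\end{equation}

The volume between the two planes, inside a fixed large ball about $x$, is comparable to $W(x)$. Volume is additive. So for standard planes $F_i$ over $P_0<\dots<P_k$, and points $x_i\in P_i$ in a set of bounded diameter,
\begin{equation}\label{eq-chain}
W(F_0,F_k)(x_0)\asymp\sum_{i<k}W(F_i,F_{i+1})(x_i),
\end{equation}
with constants independent of $k$. When $k=2$, the ratio of the two sides tends to $1$ as $W(F_0,F_2)(x_0)\to0$ and $(P_1,x_1)$ approaches $(P_0,x_0)$. Indeed, by compactness $F_1(x_1)$ then approaches $F_0(x_0)$, and the heights of the graphs add.

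\subsection{Averaging over the frame bundle}
Let $\mathbf H\cong\mathrm{PSL}(2,\R)$ be the stabilizer in $\mathrm{PSL}(2,\C)$ of a cooriented plane $\Ha$, with base point $o$. The Killing fields normal to $\Ha$ form a Minkowski space $\R^{2,1}$ on which $\mathbf H$ acts. The normal component of $Z\in\R^{2,1}$ is the function $Z(x)=-\langle Z,x\rangle$ on $\Ha\subset\R^{2,1}$. If $Z$ is future timelike then $\Ha<\exp(Z)\Ha$. Let $Z_o$ be the unit translation along the normal at $o$.

Along a family $P_t$ of increasing planes, the regions between the limits of standard planes from below and from above are disjoint. So the standard plane is unique for all but countably many $t$, and hence over almost every plane. For almost every $\ff\in\Gamma\backslash\mathrm{PSL}(2,\C)$ we can therefore define $W_Z(\ff,x)$ as the gap at $\ff x$ between the standard planes over $\ff\Ha$ and $\ff\exp(Z)\Ha$. For $h\in\mathbf H$,
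\begin{equation}\label{eq-cov}
W_{hZ}(\ff,hx)=W_Z(\ff h,x).
\end{equation}
Let $d\ff$ be the Haar probability measure. Apply \eqref{eq-chain} to the frames $\ff\exp(jtZ)$ with $j\le1/t$, and integrate. For $Z$ and $x$ in bounded sets this gives
\begin{equation}\label{eq-mean}
\int W_{tZ}(\ff,x)\,d\ff\le Ct.
\end{equation}

\begin{claim}\label{claim-jump}
The function $b(s)=\int W_{sZ_o}(\ff,o)^2\,d\ff$ is $o(s)$ as $s\to0$.
\end{claim}

\begin{proof}
Let $Z,Z'$ be unit future vectors at distance $r$ from $Z_o$ in opposite directions, so that $Z+Z'=2\cosh r\,Z_o$. If $te^r$ is less than a small constant $s_0$, then $\exp(tZ)\exp(tZ')\Ha$ lies above $\exp(t\cosh r\,Z_o)\Ha$. By \eqref{eq-chain} and \eqref{eq-cov}, whenever $d(o,x)=r$,
$$
b(t\cosh r)\le C\int W_{tZ_o}(\ff,x)^2\,d\ff.
$$
The Green function of $\Delta+2$ is comparable to $e^{-2r}$ for $r\ge1$. A bounded function $W$ is the Green potential of $(\Delta+2)W$. So \eqref{eq-gap} and \eqref{eq-mean} give
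$$
\int_1^{\log(s_0/t)}e^{-r}\,b(t\cosh r)\,dr\le C\int W_{tZ_o}(\ff,o)\,d\ff\le Ct.
$$
Substituting $s=t\cosh r$ and letting $t\to0$, we find that $b(s)/s^2$ is integrable near $0$. Since $b$ is increasing, the claim follows.
\end{proof}

By monotonicity and \eqref{eq-gap}, also $\int W_{tZ}(\ff,x)^2d\ff=o(t)$ for $Z$ and $x$ in bounded sets. For a continuous function $\varphi$ on the frame bundle, put
$$
U_t(\varphi,Z)(x)=\frac1t\int\varphi(\ff)\,W_{tZ}(\ff,x)\,d\ff.
$$

\begin{claim}\label{claim-haar}
There are $c\ge0$ and $t_j\to0$ such that $U_{t_j}(\varphi,Z)(x)\to c\,Z(x)\int\varphi\,d\ff$ for all $\varphi$, $Z$ and $x$.
\end{claim}

\begin{proof}
Let $\varphi\ge0$. For $\sigma>0$ and small $t$, the plane $\exp(tZ)\exp(tZ')\Ha$ lies between the planes $\exp(t(Z+Z'\pm\sigma Z_o))\Ha$. By Claim \ref{claim-jump}, the frames at which a gap exceeds a fixed small number have measure $o(t)$. At the other frames gaps add, up to a factor close to $1$. Hence
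$$
U_t(\varphi,Z+Z'-\sigma Z_o)-o(1)\le U_t(\varphi,Z)+U_t(\varphi,Z')\le U_t(\varphi,Z+Z'+\sigma Z_o)+o(1).
$$
Together with \eqref{eq-mean} and monotonicity in $Z$, this shows that along some sequence $t_j$ there is a limit $U(\varphi,Z)$ which is linear in $Z$. By \eqref{eq-gap} and Claim \ref{claim-jump} it solves $(\Delta+2)U=0$. By \eqref{eq-cov}, $U(1,Z)(x)=cZ(x)$ for some $c\ge0$.

Suppose $0\le\varphi\le1$. Then $0\le U(\varphi,Z)\le cZ(x)$ for future $Z$. So $U(\varphi,Z)$ is the integral of $\pk^2$ against a density which lies between $0$ and $cZ(\xi)$, where $Z(\xi)$ is the boundary datum of $Z(x)$. The functional $Z\mapsto Z(\xi)$ is null, so it spans an extreme ray of the cone of positive functionals. Hence the density is $\nu_\xi(\varphi)Z(\xi)$, for a measure $\nu_\xi$ of mass $c$ on the frame bundle.

By \eqref{eq-cov}, the map $\xi\mapsto\nu_\xi$ is $\mathbf H$-equivariant. So $\nu_\xi$ is invariant under the stabilizer of $\xi$, which is a Borel subgroup. By the theorems of Ratner and Mozes \cite{Ra,Mo}, such a measure is $\mathbf H$-invariant, and is a combination of Haar measure and measures on the countably many closed orbits. In particular $\nu_\xi=\nu$ does not depend on $\xi$, and $U(\varphi,Z)(x)=\nu(\varphi)Z(x)$.

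Finally, suppose $\varphi\le1$ is supported in the $\rho$-neighbourhood of a closed orbit, which has measure $O(\rho^3)$. Average over the frames $\ff\exp(jtZ_o)$ with $j\le\rho/t$. By \eqref{eq-chain} the sum of their gaps is bounded, so $U_t(\varphi,Z_o)(o)=O(\rho^2)$. Hence $\nu$ gives no mass to closed orbits, and $\nu=c\,d\ff$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-speed}}
Fix a small $s$ and $\varphi\ge0$. Apply \eqref{eq-chain} to about $s/t_j$ steps of size $t_j$, and let $j\to\infty$. Claim \ref{claim-haar} gives
$$
\int\varphi(\ff)\,W_{sZ_o}(\ff,o)\,d\ff\le Cs\int\varphi\,d\ff.
$$
So $W_{sZ_o}(\ff,o)\le Cs$ for almost every $\ff$. Any two planes which are at distance $t$ as seen from a point $x$ lie between two planes $\ff\Ha$ and $\ff\exp(CtZ_o)\Ha$ for which this bound holds, with $\ff o$ near $x$. So any standard planes over them are within $Ct$ of each other near $x$. Thus the image $F_P(P)$ is unique and locally Lipschitz in $P$. The map $F_P$ is determined by its image, and by compactness it depends continuously on $P$.

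By Rademacher's theorem, $W_{tZ}(\ff,x)/t$ converges boundedly, for almost every $\ff$, to the normal velocity. By Claim \ref{claim-haar} this velocity is $cZ(x)$. A Lipschitz family whose derivative agrees almost everywhere with a continuous function is $C^1$. Finally $c>0$, because $F_P(P)$ is not independent of $P$. \qed

\section{Proof of Lemma \ref{lemma-C}}\label{sec-end}

We show that the volume entropy $h(g)$ and the volume of $g$ satisfy
\begin{equation}\label{eq-goal}
h(g)\le2/c,\qquad\vol(g)\le c^3\vol(g_0).
\end{equation}
Besson, Courtois and Gallot \cite{BCG} proved that $h(g)^3\vol(g)\ge8\vol(g_0)$, with equality only if $g$ has constant curvature. So \eqref{eq-goal} proves the lemma.

\subsection{The entropy}
Let $P_t$ be the planes orthogonal to a unit speed hyperbolic geodesic. Their normal velocity is at least $1$ everywhere. By Proposition \ref{prop-speed}, the standard planes over them are the level sets of a $C^1$ function $t$ on $\Ho$ with $|\nabla t|_g\le1/c$. Along the geodesic, this function differs from arclength by a bounded amount. Hence $d_g\ge c\,d_{g_0}-C$, and $h(g)\le2/c$.

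\subsection{Regularity of the parametrizations}

\begin{proposition}\label{prop-holder}
The point $F_P(x)$ is a H\"older function of $(x,P)$, with any exponent $\alpha<1$.
\end{proposition}

\begin{proof}
Let $P,P'$ be at distance $t$ as seen from $x$. Identify them by an isometry within $O(t)$ of the identity, and use the disc model centred at $x$. Over the disc $|z|\le1-Ct$, the image of $F_{P'}$ is a normal graph over that of $F_P$, with $C^1$ norm $O(t/(1-|z|))$. Let $\Psi$ be the composition of $F_P$, the graph map and $F_{P'}^{-1}$. It has bounded hyperbolic displacement and derivative, and its Beltrami coefficient is $O(t/(1-|z|))$. In Euclidean terms,
$$
|\Psi(z)-z|\le C(1-|z|),\qquad|\bar\partial\Psi|\le Ct/(1-|z|).
$$
The Cauchy--Pompeiu formula on this disc gives $|\Psi(0)|\le Ct\log(1/t)$.
\end{proof}

\subsection{The volume}
In the hyperboloid model of $\Ho$, a cooriented plane is given by a unit spacelike vector $n$. The unit tangent bundle consists of the pairs $(x,n)$ with $x$ in that plane, and its contact form is $\theta=-\langle x,dn\rangle$. The value of $\theta$ on a motion of the plane is its normal velocity at $x$.

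Let $\II$ be the quotient by $\Gamma$ of the hypersurface $\{(p,n):p\in F_P(P)\}$. At a point of $\II$, let $x=F_P^{-1}(p)$, and let $\nu$ be the $g$-unit normal of $F_P(P)$ at $p$. Proposition \ref{prop-speed} says that on tangent vectors to $\II$,
\begin{equation}\label{eq-contact}
g(\nu,dp)=-c\,\langle x,dn\rangle.
\end{equation}
By Proposition \ref{prop-holder}, $x$ and $\nu$ are $C^\alpha$. So $\II$ is a closed $C^{1,\alpha}$ manifold of dimension five. We give it a smooth structure by writing it as a graph over a nearby smooth hypersurface. The map $\Phi_0=(x,n)$ is a homeomorphism onto the unit tangent bundle of $g_0$, and $\Phi=(p,\nu)$ maps $\II$ to the unit tangent bundle of $g$.

Mollify $\Phi_0$ and $\Phi$ at scale $\sigma$, and project back to the unit tangent bundles. This changes $p,n$ by $O(\sigma^\alpha)$ in $C^1$, and changes $x,\nu$ by $O(\sigma^\alpha)$ in $C^0$. The new $x,\nu$ have derivatives $O(\sigma^{\alpha-1})$. Let $\omega_1$ be the pullback of the contact form of $g$, and $\omega_0$ the pullback of $c\theta$, under the mollified maps. By \eqref{eq-contact},
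$$
|\omega_1-\omega_0|=O(\sigma^\alpha),\qquad|d\omega_i|=O(\sigma^{\alpha-1}).
$$
By Stokes' theorem,
$$
\int_\II\omega_1\wedge d\omega_1^2-\int_\II\omega_0\wedge d\omega_0^2
=\int_\II(\omega_1-\omega_0)\wedge(d\omega_1^2+d\omega_1\wedge d\omega_0+d\omega_0^2).
$$
The right side is $O(\sigma^{3\alpha-2})$. Take $\alpha>2/3$ and let $\sigma\to0$. The contact volume of a unit tangent bundle is a universal multiple of the Riemannian volume, so
$$
|\deg\Phi|\,\vol(g)=c^3\vol(g_0).
$$
The degree is therefore a non-zero integer, and $\vol(g)\le c^3\vol(g_0)$. This proves \eqref{eq-goal}. \qed

\end{document}
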